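\documentclass{amsart}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[A Positivstellensatz for integral inequalities]{Sums of $2d$-powers modulo divergences and a Positivstellensatz for integral inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An inequality $\int f(\nabla u)\ge 0$ for periodic maps $u:\R^n\to\R^m$, with $f$ a polynomial, is usually proved by writing the integrand as a sum of squares plus a divergence. By an example of Terpstra \cite{T}, this method is incomplete. We show that it becomes complete for all strict inequalities of this form, and remains sound, once a remainder of explicitly bounded $\ell_1$-norm is allowed. The squares can be replaced by $2d$-powers. Completeness comes from a formula for the $\ell_1$-distance to the cone of sums of $2d$-powers modulo divergences. Soundness comes from an estimate for general non-convex integrands of $p$-growth, $p\ge 2$: piecewise affine maps of mesh size $h$ determine the optimal constant up to $C(\log 1/h)^{-c}$, with effective $C$ and $c$. In particular, every strongly quasiconvex polynomial can be verified to be quasiconvex by a finite computation, and quasiconvex envelopes of coercive integrands can be computed to any prescribed accuracy.
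\end{abstract}

\maketitle

\section{introduction}

Let $H$ be the space of real $m\times n$ matrices and let $Q:=[0,1]^n$. A \emph{test function} is a $\Z^n$-periodic Lipschitz map $u:\R^n\to\R^m$. For $f:H\to\R$ we consider the inequality
\begin{equation}\label{main}
\int_Q f(\nabla u)\,dx\ge 0 \quad\text{for all test functions } u.
\end{equation}
The function $f$ is \emph{quasiconvex} if \eqref{main} holds for $f(A+\cdot)-f(A)$, for every $A\in H$. Morrey \cite{M} identified this as the condition for weak lower semicontinuity of variational integrals. Korn's inequality in $L^p$ and the $L^p$ bounds for the Beurling transform are other instances of \eqref{main}.

When \eqref{main} is false, one test function shows it. The problem is to certify \eqref{main} when it is true. For quasiconvexity, finding such means of verification is one of Ball's open problems \cite{B2}. The standard sufficient condition, polyconvexity \cite{B1}, is not necessary. For $m\ge3$, $n\ge2$, \v{S}ver\'ak \cite{S} shows that rank-one convexity is not sufficient, and Kristensen \cite{K} shows that no local condition on $f$ characterizes quasiconvexity.

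The usual tool is integration by parts followed by completion of squares. J\"ungel and Matthes \cite{JM} make this systematic, and Chernyavsky, Bramburger, Fantuzzi and Goluskin \cite{CBFG} turn it into a hierarchy of semidefinite programs. It can fail already for quadratic $f$ \cite{T}, and the dual relaxations by occupation measures have a gap \cite{FT,KR}. Finite element minimization converges to the right value, but from above; see \cite{FF} for its combination with sums of squares. Error estimates are known for special integrands whose microstructure is understood; see for example \cite{Ch,L}. We know of no earlier error estimate for general $f$, and of no earlier method which certifies every strict inequality \eqref{main}.

Here we give both. Put $W(A):=(1+|A|^2)^{p/2}$ and
\[
\lambda(f):=\inf_u \frac{\int_Q f(\nabla u)}{\int_Q W(\nabla u)} .
\]
Let $p$ be even and let $f$ be a polynomial of degree $\le p$ whose coefficients have $\ell_1$-norm $\le 1$. We call \eqref{main} \emph{strict} if $\lambda(f)>0$, that is, if $f$ is interior to the cone of polynomials of degree $\le p$ satisfying \eqref{main}. We prove that there is a computable integer $\kappa=\kappa(m,n,p)$ with the following property, for every $d\ge1$. Inequality \eqref{main} is strict if and only if, for some integer $k\ge2$, there is an identity of differential polynomials
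\begin{equation}\label{cert}
(f-k^{-1}W)^{h}=\sum_i q_i^{2d}+\sum_{j=1}^n\partial_jF_j+r,\qquad \|r\|_1<2^{-k^\kappa}.
\end{equation}
The superscript $h$ denotes homogenization, and $\|r\|_1$ is the $\ell_1$-norm of the coefficients.

The existence of \eqref{cert} rests on the representation of $\ell_1$-continuous positive functionals by measures, due to Berg, Christensen and Ressel \cite{BCR} for $d=1$ and to Ghasemi, Marshall and Wagner \cite{GMW} for general $d$. The harder point is that \eqref{cert} proves anything. The remainder $r$ involves $u$ itself as well as high derivatives of $u$, so \eqref{cert} directly controls only those $u$ which oscillate on a bounded range of scales. We show that an explicitly bounded range of scales always suffices.

Section \ref{background} collects the tools, and Section \ref{closure} computes the $\ell_1$-distance to the cone. The reduction to a bounded range of scales is carried out in Section \ref{smooth} for the quasiconvexity of smooth functions, and in Section \ref{general} for arbitrary inequalities \eqref{main}. Section \ref{psatz} derives \eqref{cert}. A smoothing lemma is proved in Section \ref{appendix}.

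\section{background}\label{background}

\begin{theorem}\label{representation}
Let $I$ be a countable set and let $d\ge1$. Suppose $\Lambda:\R[X_i\mid i\in I]\to\R$ is linear, $\Lambda(q^{2d})\ge0$ for all $q$, and $|\Lambda|\le1$ on all monomials. Then $\Lambda$ is integration against a positive Borel measure on $[-1,1]^I$.
\end{theorem}

\begin{proof}
This is \cite[Corollary 4.4]{GMW} for the free commutative monoid on $I$, with the identity involution and the constant absolute value $1$. It is deduced there from Jacobi's representation theorem \cite{J}. For $d=1$ see \cite{BCR}.
\end{proof}

Fix a real number $p\ge2$. The letters $C$ and $c$ denote positive constants depending only on $m,n,p$, which may change from line to line. All of them come from explicit inequalities, so they are effectively computable when $p$ is rational. Integrals and the norms $\|\cdot\|_q$ of functions are taken over $Q$ unless otherwise stated. Put
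\begin{gather*}
\br{A}:=(1+|A|^2)^{1/2},\qquad W(A):=\br{A}^p,\qquad \Phi_A(Y):=\br{A}^{p-2}|Y|^2+|Y|^p,\\
R_F(A,Y):=F(A+Y)-F(A)-DF(A)Y .
\end{gather*}
For vectors $a,b$, the integral $\int_0^1(1-t)|a+tb|^{p-2}dt$ is comparable to $(|a|+|b|)^{p-2}$. Taylor's formula therefore gives
\begin{equation}\label{convexity}
c\,\Phi_A(Y)\le R_W(A,Y)\le C\Phi_A(Y),\qquad R_{\Phi_A}(B,Y)\ge c\,\Phi_A(Y).
\end{equation}
Since $\int\nabla u=0$ for a test function $u$, it follows that
\begin{equation}\label{energy}
c\int\Phi_A(\nabla u)\le\int W(A+\nabla u)-W(A)\le C\int\Phi_A(\nabla u).
\end{equation}
In particular $W(A)+\|\nabla u\|_p^p\le C\int W(A+\nabla u)$.

We say that $f:H\to\R$ has \emph{growth constant} $b$ if $|f(0)|\le b$ and
\[
|f(A)-f(B)|\le b\,(\br{A}+\br{B})^{p-1}|A-B|\quad\text{for all } A,B\in H.
\]
Then $|f|\le CbW$. If $\|\nabla u-\nabla v\|_p\le\epsilon\|\nabla u\|_p$ with $\epsilon\le1$, H\"older's inequality gives
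\begin{equation}\label{holder}
\Big|\int f(A+\nabla u)-\int f(A+\nabla v)\Big|\le Cb\epsilon\int W(A+\nabla u).
\end{equation}

We use two families of finite dimensional spaces of test functions. For real $N\ge1$, let $T_N$ consist of the trigonometric polynomials with frequencies in $[-N,N]^n$. Such a polynomial $g$ satisfies $\|g\|_\infty\le CN^n\|g\|_2$ and Bernstein's inequality $\|\partial_jg\|_q\le2\pi N\|g\|_q$; see \cite{Z}. For $M\ge2$, the Jackson kernel $J_M$ is the multiple of $\prod_j(\sin\pi lz_j/\sin\pi z_j)^4$, $l=\lfloor M/2\rfloor$, with integral $1$. It is even and non-negative, its frequencies lie in $[-M,M]^n$, and
\begin{equation}\label{jackson}
\int \operatorname{dist}(z,\Z^n)J_M(z)\,dz\le C/M,\qquad J_M\ge cM^n\ \text{ on } [0,1/M]^n .
\end{equation}
Hence $\|g-J_M*g\|_q\le CM^{-1}\|\nabla g\|_q$ for periodic Lipschitz $g$.

For an integer $K\ge0$, the hyperplanes $x_i\in2^{-K}\Z$ and $x_i-x_j\in2^{-K}\Z$ $(i\ne j)$ cut $\R^n$ into congruent simplices. Let $V_K$ consist of the test functions which are affine on each simplex, and $V_K^0$ of those which also vanish on $\partial Q$. These spaces increase with $K$.

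\begin{lemma}\label{compare}\
\begin{enumerate}
\item For $u\in T_N$ there is $\varphi\in V_K$ with $\|\nabla u-\nabla\varphi\|_p\le C2^{-K}N^{n+1}\|\nabla u\|_p$.
\item For $\varphi\in V_K$ and $N\ge 2$, $\|\nabla\varphi-\nabla(J_N*\varphi)\|_p\le C(2^K/N)^{1/p}\|\nabla\varphi\|_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Interpolate at the vertices. The gradients differ by at most $C2^{-K}\|\nabla^2u\|_\infty$.

(2) Translation by $\pm z$ moves a proportion at most $C2^K|z|$ of any simplex out of that simplex. So $\|\nabla\varphi(\cdot+z)-\nabla\varphi\|_p^p\le C2^K|z|\,\|\nabla\varphi\|_p^p$. Now use Jensen's inequality and \eqref{jackson}.
\end{proof}

Finally, we need Rosenthal's inequality \cite{Ro}. If $S$ is the sum of $l$ independent copies of a random matrix $Y$ with mean zero, then
\begin{equation}\label{rosenthal}
\E|S|^p\le C\big((l\,\E|Y|^2)^{p/2}+l\,\E|Y|^p\big).
\end{equation}

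\section{closure of the cone}\label{closure}

Let $\cA$ be the real polynomial ring in a variable $s$ and the variables $\partial^\alpha u_i$, where $1\le i\le m$ and $\alpha$ runs through all multi-indices, including $0$. It has the obvious commuting derivations $\partial_1,\dots,\partial_n$, with $\partial_js=0$. Let $\cD:=\sum_j\partial_j\cA$ be the space of divergences, and let $\sum\cA^{2d}$ be the cone of finite sums of $2d$-powers. For $P\in\cA$, let $\|P\|_1$ be the sum of the absolute values of the coefficients, and put
\[
\delta(P):=\inf\big\{\|P-P'\|_1 \bigm| P'\in\textstyle\sum\cA^{2d}+\cD\big\}.
\]

Let $\cB$ be the set of pairs $(s,u)$, where $s\in[-1,1]$ and $u:\R^n\to\R^m$ is smooth with $|\partial^\alpha u_i|\le1$ for all $\alpha$ and $i$. Substitution gives a function $P(s,u)$ on $\R^n$ which is bounded by $\|P\|_1$. Call $(s,u)$ \emph{periodic} if $u$ is $R\Z^n$-periodic for some $R>0$. Let $\mu(P)$ be the infimum of the mean value of $P(s,u)$ over all periodic $(s,u)\in\cB$.

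\begin{lemma}\label{periodize}
For $P\in\cA$ and $\epsilon>0$ there is a cube on which $P(s,u)$ has average at least $\mu(P)-\epsilon$, for every $(s,u)\in\cB$.
\end{lemma}

\begin{proof}
Let $0<\theta<1$. Choose a Schwartz function $\zeta\ge0$ on $\R^n$, with integral $1$ and compactly supported Fourier transform, so concentrated that $\psi:=1_Q*\zeta$ satisfies $\int_Q(1-\psi)\le1-\theta$. Then $\sum_{k\in\Z^n}\psi(\cdot-k)=1$. By Bernstein's inequality in $L^1(\R^n)$, there is $B>0$ with
\[
\sum_k|\partial^\beta\psi(\cdot-k)|\le\int_{\R^n}|\partial^\beta\zeta|\le B^{|\beta|}\quad\text{for all }\beta.
\]
Put $R:=B/(1-\theta)$ and
\[
w(x):=\sum_k\psi(x/R-k)\,u(\theta(x-Rk)).
\]
By Leibniz' rule, $|\partial^\alpha w_i|\le(B/R+\theta)^{|\alpha|}=1$. Thus $(s,w)$ is a periodic element of $\cB$. The same expansion gives
\[
|\partial^\alpha w_i(x)-(\partial^\alpha u_i)(\theta x)|\le2(1-\psi(x/R))+2(1-\theta^{|\alpha|}).
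\]
Only finitely many variables occur in $P$. So the mean of $P(s,w)$ and the average of $P(s,u)$ on $[0,\theta R]^n$ differ by $O(1-\theta)$, uniformly in $(s,u)$. Take $\theta$ close to $1$.
\end{proof}

\begin{theorem}\label{distance}
For every $d\ge1$ and every $P\in\cA$, $\delta(P)=\max\{0,-\mu(P)\}$. In particular, the $\ell_1$-closure of $\sum\cA^{2d}+\cD$ is $\{P\mid\mu(P)\ge0\}$.
\end{theorem}

\begin{proof}
Elements of $\sum\cA^{2d}+\cD$ have non-negative mean on periodic pairs. Hence $\mu(P)\ge-\delta(P)$.

Conversely, the Hahn--Banach theorem gives a functional $\Lambda$ of norm $\le1$, non-negative on $\sum\cA^{2d}+\cD$, with $\Lambda(P)=-\delta(P)$. It vanishes on the subspace $\cD$. By Theorem \ref{representation}, it is integration against a measure $\sigma$ of mass $\le1$ on a product of copies of $[-1,1]$. We view a point of this product as a pair $(s,u)$, where $u$ is the entire function with the given derivatives at $0$. Note that $|\partial^\alpha u_i(x)|\le\exp(\sum_j|x_j|)$ for $x\in\mathbb{C}^n$.

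For $P'\in\cA$, the function $x\mapsto\int P'(s,u)(x)\,d\sigma$ is therefore entire. Its derivatives at $0$ are $\Lambda(\partial^\alpha P')$, and these vanish for $\alpha\ne0$. So
\begin{equation}\label{stationary}
\int P'(s,u)(x)\,d\sigma=\Lambda(P')\quad\text{for all } x\in\R^n.
\end{equation}
Take $P'=(\partial^\alpha u_i)^{2k}$ and let $k\to\infty$. This shows that $|\partial^\alpha u_i(x)|\le1$ $\sigma$-almost everywhere, for each $x$. Using rational $x$, we conclude that $\sigma$ is carried by $\cB$. Now average \eqref{stationary}, with $P'=P$, over the cube of Lemma \ref{periodize}. We get $\Lambda(P)\ge\min\{0,\mu(P)-\epsilon\}$ for every $\epsilon>0$.
\end{proof}

\begin{example}\label{terpstra}
The cone itself misses some strict inequalities. Let $m=n=3$ and $p=2$. There is a non-negative biquadratic form in $a,\xi\in\R^3$ which is not a sum of squares \cite{T,C}. The sums of squares of given degree form a closed cone, so we may take the form to be $\ge\epsilon|a|^2|\xi|^2$ with $\epsilon>0$. Write it as $f_0(a\otimes\xi)$, where $f_0$ is a quadratic form on $H$. Plancherel's theorem gives $\lambda(f_0+\epsilon)\ge\epsilon$.

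Suppose $f_0(\nabla u)+\epsilon s^2\in\sum\cA^2+\cD$. Set $s=0$ and compare the terms of degrees $0$ and $2$. We get $f_0(\nabla u)\in\sum_i\ell_i^2+\cD$ with $\ell_i$ linear. Taking mean values at $u=a\cos(\xi\cdot x)$ writes $f_0(a\otimes\xi)$ as a sum of squares, a contradiction.
\end{example}

\section{smooth case}\label{smooth}

For $N\ge16$ put
\[
\omega(N):=\Big(\frac{\log\log N}{\log N}\Big)^{1/p}.
\]
We first split a test function into a coarse and a fine part, each with fewer scales. The place to split is found by an energy increment argument, of the kind familiar from regularity lemmas.

\begin{lemma}\label{split}
Let $N\ge C$, $N':=N^{3/4}$, $u\in T_N$ and $A\in H$. There are $\rho>0$, $v\in T_{N'}$ and a continuous family $w_x\in T_{N'}$, $x\in Q$, such that
\[
\iint\Phi_A\big(\nabla u(x+\rho y)-\nabla v(x)-\nabla w_x(y)\big)\,dx\,dy\le C\omega(N)^p\int\Phi_A(\nabla u).
\]
\end{lemma}

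\begin{proof}
Write $\Phi:=\Phi_A$ and $E:=\int\Phi(\nabla u)$. Put $k:=\lfloor\log N/(8\log\log N)\rfloor$, which is at least $2$. Put $M_j:=N'k^{-2j}$ for $0\le j\le k$. Then $N^{1/2}\le M_j\le N'$. Define
\[
u_{-1}:=u,\qquad u_j:=J_{M_j}*u_{j-1}.
\]
Since $\nabla u_j(x)$ is the mean of $\nabla u_{j-1}(x+z)$ with respect to $J_{M_j}(z)\,dz$, \eqref{convexity} gives
\[
\int\Phi(\nabla u_{j-1})-\int\Phi(\nabla u_j)\ge c\iint\Phi\big(\nabla u_{j-1}(x+z)-\nabla u_j(x)\big)J_{M_j}(z)\,dz\,dx.
\]
The left sides telescope, so one of them, with $1\le j\le k$, is at most $E/k$. Fix this $j$ and put $v:=u_j$, $\rho:=1/M_j$. By the lower bound in \eqref{jackson},
\begin{equation}\label{coarse}
\iint\Phi\big(\nabla u_{j-1}(x+\rho y)-\nabla v(x)\big)\,dx\,dy\le CE/k.
\end{equation}

It remains to treat $g:=u-u_{j-1}$. Let $q\in\{2,p\}$. We have $\sum_{i<j}M_i^{-1}\le2\rho k^{-2}$, and so
\[
\|g\|_q\le C\rho k^{-2}\|\nabla u\|_q,\qquad\|\nabla g\|_q\le2\|\nabla u\|_q,\qquad\|\nabla^2g\|_q\le CN\|\nabla u\|_q .
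\]
Choose a smooth $\chi:Q\to[0,1]$ which vanishes near $\partial Q$, equals $1$ outside a set of measure $C/k$, and satisfies $|\nabla^i\chi|\le Ck^i$ for $i=1,2$. Extend
\[
\tilde w_x(y):=\rho^{-1}\chi(y)\,g(x+\rho y)
\]
periodically in $y$, and put $w_x:=J_{N'}*\tilde w_x$. We estimate norms in $L^q(Q\times Q)$ by integrating in $x$ first:
\begin{align*}
\|\nabla\tilde w_x(y)-\nabla g(x+\rho y)\|_q&\le C(k^{-1/q}+k^{-1})\|\nabla u\|_q,\\
\|\nabla^2\tilde w_x(y)\|_q&\le C(\rho N+k+1)\|\nabla u\|_q\le CN^{1/2}\|\nabla u\|_q .
\end{align*}
The second estimate gives $\|\nabla w_x(y)-\nabla\tilde w_x(y)\|_q\le CN^{-1/4}\|\nabla u\|_q$. Hence
\[
\iint\Phi\big(\nabla g(x+\rho y)-\nabla w_x(y)\big)\,dx\,dy\le CE/k.
\]
Together with \eqref{coarse}, this proves the lemma.
\end{proof}

Say that $F:H\to\R$ is \emph{$N$-quasiconvex} if $\int F(A+\nabla u)\ge F(A)$ for all $A\in H$ and all $u\in T_N$.

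\begin{theorem}\label{finite test}
Suppose $G\in C^2(H)$, $|D^2G(A)|\le b\br{A}^{p-2}$ for all $A$, and $G$ is $N$-quasiconvex for some $N\ge16$. Then $G+Cb\,\omega(N)W$ is quasiconvex.
\end{theorem}

\begin{proof}
We may assume $b=1$. Let $t(M)$ be the least $t\ge0$ for which $G+tW$ is $M$-quasiconvex. Then $t(N)=0$. Also $t(M)\le C$ for all $M$, because $G+CW$ is convex. We claim that
\begin{equation}\label{recursion}
t(M)\le t(M^{3/4})+C\omega(M)\quad\text{for } M\ge16.
\end{equation}
This is clear for bounded $M$, so let $M$ be large.

Put $F:=G+t(M^{3/4})W$. Fix $A\in H$ and $u\in T_M$, and put $E:=\int\Phi_A(\nabla u)$. With $\rho,v,w_x$ from Lemma \ref{split}, define
\[
Y(x,y):=\nabla u(x+\rho y),\qquad Y'(x,y):=\nabla v(x)+\nabla w_x(y).
\]
Both have mean zero on $Q\times Q$. Using the $M^{3/4}$-quasiconvexity of $F$ first in $y$ and then in $x$, we get $\iint R_F(A,Y')\ge0$.

The gradient of $Z\mapsto R_F(A,Z)$ is bounded by $C(\br{A}^{p-2}|Z|+|Z|^{p-1})$. So H\"older's inequality and Lemma \ref{split} give
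\begin{align*}
\iint|R_F(A,Y)-R_F(A,Y')|\le{}&C\br{A}^{p-2}(\|Y\|_2+\|Y'\|_2)\|Y-Y'\|_2\\
&+C(\|Y\|_p+\|Y'\|_p)^{p-1}\|Y-Y'\|_p\\
\le{}&C\omega(M)E .
\end{align*}
Thus $\int F(A+\nabla u)-F(A)\ge-C\omega(M)E$. By \eqref{energy}, this proves \eqref{recursion}.

For $N_i:=N^{(4/3)^i}$ we have $\omega(N_i)^p\le(1+i)(3/4)^i\omega(N)^p$. Summing \eqref{recursion} gives $t(N_i)\le C\omega(N)$ for all $i$. Trigonometric polynomials are dense among test functions in $W^{1,p}$, and the theorem follows.
\end{proof}

We also need a version with an additive error. Such an error swamps test functions of small energy, so we amplify these by adding up random translates.

\begin{cor}\label{additive}
Let $b\ge1$, $0<\nu\le1$ and $N\ge16$. Suppose $G\in C^3(H)$ satisfies $|D^iG(A)|\le b\br{A}^{p-i}$ for $i=2,3$, and
\begin{equation}\label{almost}
\int G(A+\nabla u)\ge G(A)-\nu\int W(A+\nabla u)
\end{equation}
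for all $A\in H$ and $u\in T_N$. Then $G+Cb\,(\nu^{1/3}+\omega(N))W$ is quasiconvex.
\end{cor}

\begin{proof}
We first check that, with $t:=|B-A|/\br{A}$,
\begin{equation}\label{basepoint}
|R_G(B,Y)-R_G(A,Y)|\le Cb\,(t+t^p)\,\Phi_A(Y).
\end{equation}
If $t\ge1/4$, each term on the left is at most $Cb(1+t)^{p-2}\Phi_A(Y)$. If $t<1/4$ and $|Y|\le\br{A}/4$, the bound on $D^3G$ shows that the left side is at most $Cb\br{A}^{p-3}|B-A||Y|^2$. If $t<1/4$ and $|Y|>\br{A}/4$, the gradient of $R_G(\cdot,Y)$ is at most $Cb|Y|^{p-1}$ on the segment $[A,B]$, and $|B-A|\le4t|Y|$. This proves \eqref{basepoint}.

Fix $A$ and a non-constant $u\in T_N$. Put
\[
\Delta:=\int R_G(A,\nabla u),\qquad e:=\frac{1}{W(A)}\int\Phi_A(\nabla u),\qquad\tau:=\nu^{2/3}.
\]
We claim that $\Delta\ge-Cb\nu^{1/3}eW(A)$. If $e\ge\tau$, this follows from $\Delta\ge-C\nu(1+e)W(A)$, which is a consequence of \eqref{almost} and \eqref{energy}.

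If $e<\tau$, choose an integer $l$ with $\tau\le le\le2\tau$. Let $x,x_1,\dots,x_l$ be independent and uniform in $Q$. The matrices $Y_i:=\nabla u(x+x_i)$ are independent and have mean zero. Put $S_i:=Y_1+\dots+Y_i$. By orthogonality and \eqref{rosenthal}, for $i\le l$,
\[
\E|S_i|^2\le2\tau\br{A}^2,\qquad\E|S_i|^p\le C\tau\br{A}^p .
\]
For fixed $x_1,\dots,x_l$, the function $\sum_iu(\cdot+x_i)$ lies in $T_N$. So \eqref{almost} and \eqref{basepoint} give
\begin{align*}
-C\nu W(A)\le\E\,G(A+S_l)-G(A)&=\sum_{i=1}^l\E\,R_G(A+S_{i-1},Y_i)\\
&\le l\Delta+Cb\,\tau^{1/2}\,le\,W(A).
\end{align*}
Divide by $l$ and use $1/l\le e/\tau$. The claim follows.

By the claim and \eqref{energy}, $G+Cb\nu^{1/3}W$ is $N$-quasiconvex. Apply Theorem \ref{finite test} to this function.
\end{proof}

\section{general case}\label{general}

We return to \eqref{main}, where $f$ need not be smooth and the inequality is assumed only at $A=0$. The plan is to construct an approximate minorant of $f$ to which Corollary \ref{additive} applies.

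\begin{lemma}\label{minorant}
There is an integer $C_0=C_0(n,p)$ with the following property. Suppose $K\ge1$, $f$ has growth constant $1$, and $\int f(\nabla\varphi)\ge0$ for all $\varphi\in V_{C_0K^2}$. Then there is a Borel function $g$ with $-CW\le g\le f$ and $g(0)\ge0$ such that, with $\nu=C/K$,
\begin{equation}\label{almost g}
\int g(A+\nabla\varphi)\ge g(A)-\nu\int W(A+\nabla\varphi)\quad\text{for all } A\in H,\ \varphi\in V_K.
\end{equation}
\end{lemma}

\begin{proof}
Put $j:=\lceil p+n+1\rceil K$ and $S:=K+2j$. Choose $C_0$ so that $KS+2\le C_0K^2$. For $0\le L\le KS$ define
\[
f_L(A):=\inf\Big\{\int f(A+\nabla\psi)\Bigm|\psi\in V_L^0\Big\}.
\]
This function is upper semicontinuous, $f_L\le f$, and $f_L(0)\ge0$.

To \emph{insert} $\psi\in V_L^0$ in a dyadic cube $x_0+2^{-i}Q$ means to add $2^{-i}\psi(2^i(x-x_0))$ on that cube and its $\Z^n$-translates. The function added lies in $V^0_{L+i}$.

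Given $A$, there is an element of $V_2$ whose gradient is $A$ on one dyadic cube of side $1/4$ and has norm at most $C|A|$ everywhere. Insert any $\psi\in V_L^0$ in that cube. The hypothesis gives $0\le4^{-n}f_L(A)+CW(A)$. Hence $|f_L|\le CW$.

Next we show that, for $L+S\le KS$ and $\varphi\in V_K$,
\begin{equation}\label{compose}
f_{L+S}(A)\le\int f_L(A+\nabla\varphi)+C2^{-K}\int W(A+\nabla\varphi).
\end{equation}
We may assume $\varphi(0)=0$. Take $2^{-j}\varphi(2^jx)\in V_{K+j}$ and replace its values at the vertices on $\partial Q$ by $0$. This changes it only in those period cells of side $2^{-j}$ which touch $\partial Q$. These cells have total measure at most $C2^{-j}$. On them the new gradient is bounded by
\[
C2^K\|\nabla\varphi\|_\infty\le C2^{K+nK/p}\|\nabla\varphi\|_p.
\]
So their contribution to the integral of $f(A+\nabla\,\cdot\,)$ is at most
\[
C2^{(p+n)K-j}\int W(A+\nabla\varphi)\le C2^{-K}\int W(A+\nabla\varphi).
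\]

On each simplex of the remaining cells the gradient is a constant $B$. The dyadic cubes of side $2^{-S}$ contained in the simplex fill a proportion at least $1-C2^{-j}$ of it, and this proportion is the same for all simplices. In each such cube insert a near minimizer for $f_L(A+B)$. The resulting function lies in $V^0_{L+S}$. Up to an arbitrarily small error, the cubes contribute $\theta\int f_L(A+\nabla\varphi)$, where $1-C2^{-j}\le\theta\le1$. The uncovered parts of the simplices contribute at most $C2^{-j}\int W(A+\nabla\varphi)$. Since $|f_L|\le CW$, this proves \eqref{compose}.

Now put $g:=K^{-1}\sum_{i=0}^{K-1}f_{iS}$ and average \eqref{compose} over $L=iS$. The left side becomes $g(A)+(f_{KS}(A)-f_0(A))/K$, which is at least $g(A)-CW(A)/K$. This gives \eqref{almost g}.
\end{proof}

\begin{lemma}\label{smoothing}
Let $f,g,K,\nu$ be as in Lemma \ref{minorant}, and suppose $\nu^{1/2}\le\eta\le c$. Then there is $G\in C^3(H)$ such that
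\begin{enumerate}
\item $G\le f+C\eta W$ and $G(0)\ge0$;
\item $|D^iG(A)|\le\eta^{-C_1}\br{A}^{p-i}$ for $i=1,2,3$, where $C_1=C_1(m,n,p)\ge1$;
\item \eqref{almost g} holds with $G$ in place of $g$ and $C\nu$ in place of $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
See Section \ref{appendix}.
\end{proof}

Define $\lambda_K(f)$ in the same way as $\lambda(f)$, but with the infimum restricted to $V_K$.

\begin{theorem}\label{rate}
If $f$ has growth constant $b$, then for all $K\ge1$
\[
0\le\lambda_K(f)-\lambda(f)\le CbK^{-c}.
\]
\end{theorem}

\begin{proof}
The function $f-\lambda_K(f)W$ has growth constant $Cb$. After rescaling it and renaming $K$, it suffices to prove the following for large $K$: if $f$ satisfies the hypotheses of Lemma \ref{minorant}, then $\lambda(f)\ge-CK^{-c}$.

Apply Lemma \ref{smoothing} with $\eta:=K^{-1/(4pC_1)}$. The derivatives of $G$ are then bounded in terms of $b':=\eta^{-C_1}=K^{1/(4p)}$. Put $N:=2^{K/(2n+2)}$. By Lemma \ref{compare}(1), gradients of elements of $T_N$ are approximated by gradients of elements of $V_K$ with relative error $C2^{-K/2}$. So, by \eqref{holder} and Lemma \ref{smoothing}(3), $G$ satisfies \eqref{almost} on $T_N$ with $Cb'/K$ in place of $\nu$. By Corollary \ref{additive}, $G+\epsilon W$ is quasiconvex, where
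\[
\epsilon:=Cb'\big((b'/K)^{1/3}+(\log K/K)^{1/p}\big)\le CK^{-c}.
\]
For every test function $u$ we therefore have
\[
\int\big(f+(C\eta+\epsilon)W\big)(\nabla u)\ge\int(G+\epsilon W)(\nabla u)\ge G(0)+\epsilon\ge0.
\]
Thus $\lambda(f)\ge-C\eta-\epsilon\ge-CK^{-c}$.
\end{proof}

For $f$ bounded below, the quasiconvex envelope is $f^{qc}(A)=\inf_u\int f(A+\nabla u)$; see \cite{D}. Let $f^{qc}_K(A)$ be the same infimum taken over $V_K$.

\begin{cor}\label{envelope}
Suppose $f$ has growth constant $1$ and $f\ge aW-a^{-1}$, where $a>0$. Then
\[
0\le f^{qc}_K(A)-f^{qc}(A)\le C'K^{-c},
\]
where $C'$ depends effectively on $m,n,p,a$ and $|A|$.
\end{cor}

\begin{proof}
Theorem \ref{rate}, applied to $f(A+\cdot)-f^{qc}_K(A)$, gives
\[
\int f(A+\nabla u)\ge f^{qc}_K(A)-C'K^{-c}\int W(\nabla u).
\]
It is enough to consider $u$ with $\int f(A+\nabla u)\le f(A)$. For these, $\int W(\nabla u)$ is bounded in terms of $a$ and $|A|$.
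\end{proof}

\begin{cor}\label{constants}
Let $L_1,L_2$ be linear maps of norm $\le1$ from $H$ to Euclidean spaces. Suppose $\|\nabla u\|_p\le a\|L_1\nabla u\|_p$ for all test functions. Let $\Gamma$ be the best constant in $\|L_2\nabla u\|_p\le\Gamma\|L_1\nabla u\|_p$, and let $\Gamma_K$ be the best constant on $V_K$. Then
\[
0\le\Gamma^p-\Gamma_K^p\le Ca^{2p}K^{-c}.
\]
\end{cor}

\begin{proof}
The function $f(A):=\Gamma_K^p|L_1A|^p-|L_2A|^p$ has growth constant $Ca^p$, and $\lambda_K(f)\ge0$. Apply Theorem \ref{rate}, replace $u$ by $tu$, and let $t\to\infty$. This gives $\int f(\nabla u)\ge-Ca^pK^{-c}\|\nabla u\|_p^p$.
\end{proof}

\section{Positivstellensatz}\label{psatz}

In this section $p$ is an even integer and $f$ is a polynomial on $H$ of degree $\le p$. Its homogenization is $f^h:=s^pf(\nabla u/s)\in\cA$. If $\|f\|_1\le1$, then $f$ has growth constant $C$.

\begin{theorem}\label{effective}
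Suppose $\|f\|_1\le1$.
\begin{enumerate}
\item If $f$ satisfies \eqref{main}, then $\delta(f^h)=0$.
\item If $\delta(f^h)\le\epsilon\le1/2$ with $\epsilon>0$, then $\lambda(f)\ge-C(\log1/\epsilon)^{-c}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Rescaling the period in \eqref{main} shows that $f^h(s,u)$ has non-negative mean for periodic $u$ and $s\ne0$. By continuity the same is true for $s=0$. Apply Theorem \ref{distance}.

(2) Let $u\in T_N$ have mean zero, and put $E:=\int W(\nabla u)\ge1$. Then $\|u\|_\infty\le CN^nE^{1/p}$. Put
\[
s:=cN^{-n-1}E^{-1/p},\qquad v(x):=2\pi Ns\,u\big(x/(2\pi N)\big).
\]
By Bernstein's inequality, $|\partial^\alpha v_i|\le2\pi Ns\|u\|_\infty\le1$. Thus $(s,v)$ is a periodic element of $\cB$. The mean of $f^h(s,v)$ is $s^p\int f(\nabla u)$, and it is at least $-\epsilon$ by Theorem \ref{distance}. Hence
\[
\int f(\nabla u)\ge-C\epsilon N^{p(n+1)}\int W(\nabla u)\quad\text{for all } u\in T_N.
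\]
Take $N=4^K$. By Lemma \ref{compare}(2) and \eqref{holder},
\[
\lambda_K(f)\ge-C\big(\epsilon\,4^{Kp(n+1)}+2^{-K/p}\big).
\]
We may assume $\epsilon$ is small. Choose the largest $K$ with $4^{Kp(n+1)}\le\epsilon^{-1/2}$ and apply Theorem \ref{rate}.
\end{proof}

\begin{cor}\label{certificate}
There is a computable integer $\kappa=\kappa(m,n,p)$ such that, for every $d\ge1$ and every $f$ with $\|f\|_1\le1$, the following are equivalent.
\begin{enumerate}
\item $\lambda(f)>0$.
\item For some integer $k\ge2$ there are $q_i,F_j,r\in\cA$ with
\[
(f-k^{-1}W)^h=\sum_iq_i^{2d}+\sum_{j=1}^n\partial_jF_j+r,\qquad\|r\|_1<2^{-k^\kappa}.
\]
\end{enumerate}
More precisely, such an identity exists whenever $\lambda(f)\ge1/k$, and it implies $\lambda(f)\ge1/(2k)$.
\end{cor}

\begin{proof}
We have $\lambda(f-k^{-1}W)=\lambda(f)-1/k$ and $\|f-k^{-1}W\|_1\le C$. If $\lambda(f)\ge1/k$, the identity exists by Theorem \ref{effective}(1). Conversely, by Theorem \ref{effective}(2), the identity implies $\lambda(f)-1/k\ge-Ck^{-c\kappa}$. Choose $\kappa$ so that $Ck^{-c\kappa}\le1/(2k)$ for all $k\ge2$.
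\end{proof}

Put $\gamma(f):=\sup\{t\in\R\mid f-tW\text{ is quasiconvex}\}$. We call $f$ \emph{strongly quasiconvex} if $\gamma(f)>0$.

\begin{cor}\label{computable}
There is an algorithm which, given $m,n,p$, a polynomial $f$ of degree $\le p$ with rational coefficients, and a rational $\epsilon>0$, computes $\lambda(f)$ and $\gamma(f)$ to within $\epsilon$. In particular, the strongly quasiconvex rational polynomials are recursively enumerable.
\end{cor}

\begin{proof}
Assume $\|f\|_1\le1$. Define $\gamma_N(f)$ like $\gamma(f)$, using $N$-quasiconvexity. The function $f-tW$ is convex for $t\le-C$ and strictly concave for $t\ge C$, so $|\gamma_N(f)|\le C$. By Theorem \ref{finite test},
\[
0\le\gamma_N(f)-\gamma(f)\le C\omega(N).
\]
Theorem \ref{rate} gives the corresponding bound for $\lambda_K(f)-\lambda(f)$. Both $\lambda_K(f)$ and $\gamma_N(f)$ are defined by polynomial inequalities with rational coefficients in finitely many variables; for $\gamma_N(f)$, use the Fourier coefficients of $2\pi u$ as coordinates. They can therefore be computed by quantifier elimination over $\R$.
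\end{proof}

\begin{rem}
(i) By Example \ref{terpstra}, the remainder $r$ in Corollary \ref{certificate} cannot be omitted. For ordinary polynomials, small $\ell_1$-perturbations into the cone of sums of squares are studied in \cite{BCR,LN}. There it is immediate that the perturbation has a small effect on the inequality. Here that step is Theorem \ref{rate}.

(ii) The bound on $r$ is strict, so the $q_i$ and $F_j$ can be chosen with rational coefficients. For $d=1$, once degrees and orders of derivatives are bounded, minimizing $\|r\|_1$ is a semidefinite program.

(iii) Theorem \ref{finite test} is consistent with \cite{K}, since $N$-quasiconvexity is not a local condition on $G$.

(iv) Corollary \ref{constants} applies to Korn's inequality, where $L_1A$ is the symmetric part of $A$, and to the periodic Beurling transform, where $L_1\nabla u=\bar\partial u$ and $L_2\nabla u=\partial u$.

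(v) The results have three limitations. They do not decide the borderline case $\lambda(f)=0$. Theorem \ref{distance} covers all differential polynomials, but the effective statements are proved only for integrands depending on $\nabla u$. Finally, the bounds are far too large for practical computation, and we do not claim that the rate in Theorem \ref{rate} is optimal.
\end{rem}

\section{appendix}\label{appendix}

We prove Lemma \ref{smoothing}. To obtain (2), $g$ must be mollified at a scale proportional to $\br{A}$, whereas \eqref{almost g} is preserved by mollification at a fixed scale. So we mollify at every dyadic scale and take a regularized maximum, as in Richberg's smoothing of plurisubharmonic functions \cite{Ri}.

Let $Z$ be the sum of four independent random matrices, each uniform on $[-1,1]^{m\times n}$. For integers $l\ge0$ put
\[
r_l:=2^l,\qquad g_l(A):=\E\,g(A+\eta r_lZ).
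\]
The density of $Z$ has compact support and bounded weak derivatives up to order $3$. So $g_l\in C^3(H)$ and
\begin{equation}\label{mollified}
|D^ig_l(A)|\le C(\eta r_l)^{-i}(\br{A}+\eta r_l)^p\qquad(0\le i\le3).
\end{equation}

\begin{lemma}\label{monotone}
If $l\le l'$ and $r_{l'}\le\br{A}$, then $g_l(A)\le g_{l'}(A)+C\nu W(A)$. Also $g_0(0)\ge-C\nu$.
\end{lemma}

\begin{proof}
The function $t\operatorname{dist}(x_j,\Z)\,e_i$ lies in $V_1$. Its gradient takes each of the values $\pm t\,e_i\otimes e_j$ on half of $Q$. Let $X$ be a random matrix with independent symmetric entries and $|X|\le a$. Applying \eqref{almost g} to one entry at a time gives
\[
g(B)\le\E\,g(B+X)+C\nu(\br{B}+a)^p .
\]
Taking $B=0$ and $X=\eta Z$ proves the second assertion.

For $k\ge1$, the uniform law on $[-2^k,2^k]$ is the convolution of the uniform laws on $[-1,1]$ and on the odd integers in $[-2^k,2^k]$. Hence $\eta r_{l'}Z$ has the law of $\eta r_lZ+X$, where $X$ is as above, is independent of $Z$, and satisfies $|X|\le C\br{A}$. Take $B=A+\eta r_lZ$ and average.
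\end{proof}

\begin{proof}[Proof of Lemma \ref{smoothing}]
Put
\[
G_l(A):=g_l(A)+\eta\big(p\,r_l^{p-1}\br{A}-(p-1)r_l^p\big),\qquad\tau_l:=\eta r_l^p/2 .
\]
The term added to $g_l$ is convex. Writing $x_l:=r_l/\br{A}$, we have
\begin{equation}\label{upper}
G_l(A)+\tau_l\le g_l(A)+\eta W(A)\big(p\,x_l^{p-1}-x_l^p/2\big).
\end{equation}
By \eqref{mollified}, $|g_l(A)|\le CW(A)(1+\eta^px_l^p)$. Since $\eta$ is small and $p\ge2$, it follows that
\begin{equation}\label{large}
G_l(A)+\tau_l\le W(A)\,(C-\eta x_l^p/4)\quad\text{if } x_l\ge1/\eta.
\end{equation}
In particular $G_l+\tau_l\to-\infty$ locally uniformly as $l\to\infty$.

Let $\vartheta(y):=\max\{0,1+y\}^4$, a convex $C^3$ function. Define $G(A)$ to be the unique $t\in\R$ with
\begin{equation}\label{implicit}
\sum_{l\ge0}\vartheta\Big(\frac{G_l(A)-t}{\tau_l}\Big)=1.
\end{equation}
The sum is locally finite in $(A,t)$. It decreases from $\infty$ to $0$ in $t$, strictly where it is positive, so $G$ is well defined. Each term in \eqref{implicit} is at most $1$, and therefore $G\ge G_l$ for all $l$. Call $l$ \emph{active} at $A$ if its term is non-zero, that is, if $G_l(A)+\tau_l>G(A)$.

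We claim that every active index satisfies
\begin{equation}\label{active}
c\le x_l\le1/\eta .
\end{equation}
Choose $l'$ with $r_{l'}\le\br{A}<2r_{l'}$. Then
\[
G(A)\ge G_{l'}(A)\ge g_{l'}(A)+2^{-p}\eta W(A)\ge-CW(A).
\]
By \eqref{large}, indices with $x_l\ge1/\eta$ are inactive. If $x_l<c$, then $l\le l'$, and \eqref{upper} and Lemma \ref{monotone} give
\[
G_l(A)+\tau_l\le g_{l'}(A)+(C\nu+\eta p\,c^{p-1})W(A).
\]
Since $\nu\le\eta^2$, this is less than $G(A)$ when $c$ and $\eta$ are small. This proves \eqref{active}.

(1) Let $l$ be active at $A$. Then $\eta r_l\le\br{A}$. Since $g\le f$, we get $g_l(A)\le f(A)+C\eta x_lW(A)$. So, by \eqref{upper},
\[
G(A)\le f(A)+\eta W(A)\big(Cx_l+p\,x_l^{p-1}-x_l^p/2\big)\le f(A)+C\eta W(A).
\]
Also $G(0)\ge G_0(0)=g_0(0)+\eta\ge\eta-C\nu\ge0$.

(2) Fix $A_0$. Measure matrices in units of $\br{A_0}$, and measure $t$, $G_l$ and $\tau_l$ in units of $W(A_0)$. By \eqref{active}, at most $C\log(1/\eta)$ indices are active at $A_0$. For these, $\tau_l$ lies between $\eta^C$ and $\eta^{-C}$. By \eqref{mollified}, their $G_l$ have derivatives of orders $1,2,3$ at most $\eta^{-C}$ at $A_0$. The inactive terms of \eqref{implicit} vanish to third order. At $(A_0,G(A_0))$, all derivatives of order at most $3$ of the left side of \eqref{implicit} are thus at most $\eta^{-C}$. Its derivative in $t$ has absolute value at least $\eta^C$, because $\vartheta'\ge4\vartheta$ wherever $\vartheta\le1$. The implicit function theorem shows that $G$ is $C^3$, with derivatives at most $\eta^{-C_1}$ in these units. This is (2).

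(3) Subtract \eqref{implicit} at $A$ from \eqref{implicit} at $B$ and use the convexity of $\vartheta$. This gives
\[
G(B)-G(A)\ge\sum_l w_l\,\big(G_l(B)-G_l(A)\big)\quad\text{for all } B\in H,
\]
where the weights $w_l\ge0$ are proportional to $\tau_l^{-1}\vartheta'((G_l(A)-G(A))/\tau_l)$ and have sum $1$. They do not depend on $B$, and they vanish unless $l$ is active at $A$. For active $l$ and $\varphi\in V_K$, \eqref{almost g} and the convexity of $G_l-g_l$ give
\begin{align*}
\int G_l(A+\nabla\varphi)-G_l(A)&\ge-\nu\,\E\int W(A+\eta r_lZ+\nabla\varphi)\\
&\ge-C\nu\int W(A+\nabla\varphi),
\end{align*}
because $\eta r_l\le\br{A}$. Take $B=A+\nabla\varphi(x)$ above and integrate. This proves (3).
\end{proof}

\end{document}
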